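\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\Risk}{\mathfrak R_n}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\TV}{\operatorname{TV}}

\title{An Information Bound for Machine Learning\\ in Nonlinear Semiparametric Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
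This paper determines how accurately a parameter can be estimated when its nuisance functions are known only to be approximable by function classes of given complexity. For general conditional moment and likelihood models, the minimax risk at the least favorable classes is governed by a variational problem with a single observation. In that problem the nuisance function becomes unobserved heterogeneity, whose mutual information with the data is at most the complexity divided by the sample size. The characterization is sharp up to constants for averages of arbitrary bounded functions of the nuisance. For other smooth finite-dimensional parameters it is sharp up to a logarithm in the sampling term. We solve the variational problem for partially linear models with any smooth increasing link and for missing data, with arbitrary approximation rates. We attain the oracle rate in sparse single index models without restricting the functions that orthogonalization introduces. Finally, we show that in smooth likelihood models the $n^{-1/4}$ first-stage rate is necessary unless some informative moment is free of the nuisance, even when orthogonal moments of every order exist.
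\end{abstract}

\section{Introduction}

Many economic parameters are identified by a conditional moment restriction (CMR) that involves unknown functions of the covariates. Orthogonal machine learning fits these functions with a flexible learner and then uses a moment that is insensitive to the errors of the fit. For single index CMRs, Nekipelov, Semenova and Syrgkanis (2022), henceforth NSS, show that a first-stage error $g_n$ enters the final rate only through $g_n^2$. The oracle rate follows when every nuisance function, including those created by the orthogonalization, is learned at about the rate $n^{-1/4}$. This is a sufficient condition for one method. The underlying question is what the best method achieves, given the model and the quality of the available learners. Sharp answers have so far been found one family of models at a time.

We give one answer for all models whose nuisance functions depend on the conditioning variables. Suppose that a nuisance function $g_0(X)$ lies in, or near, a known class of $e^R$ functions. Replace the approximating function by an unobserved random variable whose mutual information with one observation, given $X$, is at most $R/n$. Then ask how far apart two parameter values can be while the observed distributions stay within Hellinger distance $n^{-1/2}$. We show that this distance is the minimax risk at the least favorable class. The result allows several nuisance functions of different complexities and any approximation errors. It assumes neither an influence function nor point identification.

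Three applications follow. First, we find the exact rate in the partially linear model with a general link, the leading example of NSS, for a scalar effect of a binary treatment. The usual product of the two first-stage rates is replaced by an entropy sum for the easier nuisance function, truncated at the complexities at which the two functions are learned. A squared term appears exactly when the link is neither affine nor exponential. The same entropy sum governs missing data. Second, for sparse single index CMRs, the oracle rate needs no assumption on the learnability of the propensity score or of any other correction term. Third, we prove converses. Neyman orthogonality is necessary for the oracle rate with a slow first stage, and orthogonality of higher order cannot relax the threshold $n^{-1/4}$ for a general class of functions.

\paragraph{Literature review.} The paper draws on work about orthogonal estimation, about black-box lower bounds, and about information-theoretic methods.

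The first literature supplies sufficient conditions (Chernozhukov et al., 2018; NSS; Foster and Syrgkanis, 2023). Mackey et al.\ (2018) and Bonhomme et al.\ (2024) construct moments that are orthogonal to higher order. Robins and Rotnitzky (2001) recognized the special role of the identity and log links for double robustness. Hirshberg and Wager (2021) show that balancing can replace estimation of the correction term for linear functionals over Donsker classes.

The second literature is the closest. Balakrishnan et al.\ (2023), Jin and Syrgkanis (2025) and Jin et al.\ (2025) fix a first-stage estimate and prove sharp bounds in terms of its error, for quadratic functionals, linear functionals of generalized regressions, and the partially linear model. Gu (2025) asked for the minimax risk when one is given the learner's function class instead. Gu et al.\ (2026) and Gu (2026) show that the product rate can then be improved, and Hu and Simchi-Levi (2026) determine the sharp rate in the partially linear model. These three papers measure complexity by local Rademacher averages, and the first extends its upper bound to linear functionals. The identity link with one class per nuisance function in Corollary~\ref{cor:te} is the finite-class counterpart of their results, and we claim no novelty for that case. Our contribution is the characterization for general models and its consequences for nonlinear ones.

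The third literature provides our tools. Donoho and Liu (1991) characterize linear problems over convex models by a Hellinger modulus; see also Polyanskiy and Wu (2019). Our modulus adds information constraints to theirs, and we borrow their bisection argument. The upper bound uses the chain rule as in Yang and Barron (1999), posterior sampling as in Russo and Van Roy (2016), and a minimax exchange as in Foster et al.\ (2021). The lower bound uses soft covering (Wyner, 1975; Han and Verd\'u, 1993) in its superposition form (Cuff, 2013). Hiding a nuisance function in a mixture is a standard device in this area (Robins and Ritov, 1997; Cai and Guo, 2017).

Section~\ref{sec:setup} defines the problem and gives examples. Section~\ref{sec:theory} states the characterization, and Section~\ref{sec:app} evaluates it. Appendix~\ref{app:lower} develops the lower bound. Appendices~\ref{app:main} and~\ref{app:app} contain the remaining proofs.

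\section{Set-Up}\label{sec:setup}

We observe $n\ge2$ independent copies of $W=(X,O)$. The nuisance functions depend on the covariate $X$, and $O$ collects outcomes and treatments. A typical restriction is
\begin{equation}\label{eq:cmr}
\E[m(O,Z,\theta_0,g_0(X))\mid X]=0,
\end{equation}
where $Z=z(X)$ is a known function of $X$. It is convenient to gather everything that varies with $x$ into one \emph{state} $u(x)$: the conditional law of $O$, the nuisance values, and the values of their approximations. All spaces below are standard Borel and all maps are measurable.

\begin{definition}[Model]
A model consists of
\begin{enumerate}
\item a state space $\mathcal U$ and a kernel $u\mapsto\mu_u$ of laws for $O$, dominated by a $\sigma$-finite measure $\nu$;
\item maps $v_0,v_1,\dots,v_K$ on $\mathcal U$, where $K\ge0$, and complexities $1\le R_1\le\dots\le R_K$;
\item a subset $\Theta$ of a metric space with metric $\rho$ and, for each $\theta\in\Theta$, a set $\cL_\theta$ of probability laws on $\mathcal U$.
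\end{enumerate}
\end{definition}

The coordinate $v_0$ is the known part of the state. The coordinates $v_1,\dots,v_K$ are the parts that learners can represent.

\begin{definition}[Minimax risk]
A \emph{dictionary} consists of a covariate space with a $\sigma$-finite measure $\nu_X$, a function $z$ on it, and sets $\cG_1,\dots,\cG_K$ of functions on it with $\log|\cG_j|\le R_j$. A law $P$ of $W$ belongs to $\cP_\theta$ if $P_X\ll\nu_X$ and there are a function $u(\cdot)$ and elements $M_j\in\cG_j$ such that, almost surely,
\[
O\mid X\sim\mu_{u(X)},\qquad v_0(u(X))=z(X),\qquad v_j(u(X))=M_j(X)\quad(1\le j\le K),
\]
and the law of $u(X)$ lies in $\cL_\theta$. The minimax risk $\Risk$ is the infimum of the numbers $t$ such that, for every dictionary, some possibly randomized estimator obeys
\[
P^n\{\rho(\widehat\theta,\theta)>t\}\le1/4\qquad\text{for all }\theta\in\Theta\text{ and }P\in\cP_\theta .
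\]
\end{definition}

The estimator knows the model and the dictionary, and may use the sample in any way. The covariate distribution is unknown. We now define the problem with one observation. Write $H^2(P,P')=\int(\sqrt{dP}-\sqrt{dP'})^2$.

\begin{definition}[Information modulus]
A \emph{latent design} for $\theta$ is a law $Q$ of $(X,U,O)$, on any covariate space equipped with a function $z$, such that $O\mid(X,U)\sim\mu_U$, $v_0(U)=z(X)$, and the law of $U$ lies in $\cL_\theta$. Put $V_j=v_j(U)$ and define the conditional mutual informations
\[
I_j(Q)=I(V_1,\dots,V_j;\,O\mid X).
\]
A \emph{latent pair} for $(\theta,\theta')$ consists of latent designs $Q$ for $\theta$ and $Q'$ for $\theta'$ with the same covariate space and the same $z$. For such a pair write $H=H(Q_{XO},Q'_{XO})$ and $\iota_j=I_j(Q)+I_j(Q')$. The information modulus is
\begin{equation}\label{eq:modulus}
\omega(x,y)=\sup\big\{\rho(\theta,\theta'):\ \text{some latent pair has }H^2\le x\text{ and }\iota_j\le yR_j\text{ for all }j\big\}.
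\end{equation}
\end{definition}

In a latent design the state need not be a function of $X$. It is unobserved heterogeneity. No function class appears in \eqref{eq:modulus}.

To see the modulus at work, take the partially linear logistic model
\[
\Pr(Y=1\mid D,X)=G(\theta_0D+f_0(X)),
\]
with a binary treatment $D$, $\theta_0\neq0$, and $f_0$ in a class of size $e^R$. Replace $f_0(X)$ by a latent variable equal to $f^\circ\pm\delta$ with equal probabilities. It carries information of order $\delta^2$ about $(D,Y)$. For generic $f^\circ$, the observed log odds ratio moves by an amount of order $\delta^2$, so the same observed law arises from another value of $\theta$ without heterogeneity. The constraint $\delta^2\lesssim R/n$ therefore permits an error of order $R/n$. A latent propensity score that is correlated with the sign also shifts the odds ratio. But then $D$ is informative about the sign, so this correlation is charged to the same budget. This is why the propensity score can be left unrestricted.

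\subsection{Examples}

\begin{example}[CMR with a learner]
Suppose that \eqref{eq:cmr} holds and that $g_0$ is within $L^2(P_X)$ distance $a$ of a class $\cG_1$. Take $u=(z,\mu,\gamma,\tilde\gamma)$, $v_0(u)=z$ and $v_1(u)=\tilde\gamma$. Let $\cL_\theta$ contain the laws under which $\int m(o,z,\theta,\gamma)\,\mu(do)=0$ almost surely and $\E|\gamma-\tilde\gamma|^2\le a^2$. Further nuisance functions, other $L^q$ norms, overlap conditions and likelihood restrictions are added in the same way.
\end{example}

\begin{example}[Average parameters]\label{ex:avg}
Let $\cL$ be a nonempty convex set of laws on $\mathcal U$ and let $\varphi$ be a bounded real function. We call $\theta$ an \emph{average parameter} if $\cL_\theta=\{\pi\in\cL:\int\varphi\,d\pi=\theta\}$, with $\Theta$ the set of attainable values and $\rho(\theta,\theta')=|\theta-\theta'|$. This covers $\theta_0=\E[m(O,Z,g_0(X))]$ for any bounded $m$, smooth or not. Average treatment effects and the value of the optimal treatment rule are special cases.
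\end{example}

\begin{example}[A fixed first stage]\label{ex:fixed}
Take $K=0$, let $v_0$ contain the value of a given estimate $\widehat g$, and let $\cL_\theta$ bound its error. This is the setting of Balakrishnan et al.\ (2023), at the least favorable $\widehat g$.
\end{example}

\subsection{Remarks}

\begin{remark}[Scope]
Our upper bounds hold for every dictionary, and our lower bounds hold for some dictionary. They describe what complexity and approximation error alone can guarantee. Special classes, such as H\"older balls, can permit faster rates (Robins et al., 2008).
\end{remark}

\begin{remark}[Computation]
Our estimators come from a minimax theorem and may depend on the stated approximation errors. We make no claim about efficient computation or about limit distributions.
\end{remark}

\section{Theoretical results}\label{sec:theory}

\paragraph{Notation.} Let $S_j=R_1+\dots+R_j$, $S=(S_j)_{j\le K}$, $\iota=(\iota_j)_{j\le K}$ and $C_K=64(K+1)^2$. A \emph{gauge} is a continuous concave function $\Omega:[0,\infty)^{K+1}\to[0,\infty)$ that is nondecreasing in each argument. Inequalities involving a gauge are required only of latent pairs with finite $\iota$. We use the standard inequalities $\TV\le H$, $H^2\le\mathrm{KL}$ and $H^2(P^n,P'^n)\le nH^2(P,P')$.

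\begin{assumption}[Convexity]\label{ass:convex}
Each set $\cL_\theta$ is convex.
\end{assumption}

Assumption~\ref{ass:convex} concerns laws of the state. It holds whenever $\cL_\theta$ is defined by almost sure restrictions and bounds on expectations, as in all our examples. It places no restriction on the shape of the moment function or of the classes $\cG_j$.

Call a finite set $\Theta_n\subset\Theta$ with at least two elements an \emph{$r$-net} if, for every dictionary, every $\theta$ and every $P\in\cP_\theta$, there are $\theta_1\in\Theta_n$ and $P_1\in\cP_{\theta_1}$ with $\rho(\theta,\theta_1)\le r$ and $H(P,P_1)\le1/(8\sqrt n)$.

\begin{theorem}[Information Bound]\label{thm:main}
Suppose Assumption~\ref{ass:convex} holds.
\begin{enumerate}
\item[(a)] In every model,
\[
\Risk\ \ge\ \frac12\,\omega\Big(\frac1{C_Kn},\frac1{C_Kn}\Big).
\]
\item[(b)] If $\Theta_n$ is an $r$-net, then
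\[
\Risk\ \le\ r+\omega\Big(\frac{C_K\log|\Theta_n|}{n},\frac{C_K}{n}\Big).
\]
\item[(c)] For every average parameter,
\[
\frac1{2C_K}\,\omega\Big(\frac1n,\frac1n\Big)\ \le\ \Risk\ \le\ 3C_K\,\omega\Big(\frac1n,\frac1n\Big).
\]
\end{enumerate}
\end{theorem}

This theorem is the central result of the paper. It holds for every $n$, and its constants depend only on the number of classes. By part (c), an average parameter is estimable at the rate $n^{-1/2}$ if and only if $\omega(1/n,1/n)=O(n^{-1/2})$. Part (b) covers overidentified and vector parameters. A bounded finite-dimensional parameter on which the law depends in a Hellinger-Lipschitz way has a $1/n$-net with $\log|\Theta_n|=O(\log n)$. Parts (a) and (b) then differ by a logarithm in the first argument of $\omega$, and only by a constant in the argument that carries the nuisance complexity.

All our upper bounds rest on the next lemma. Its idea is that a posterior distribution over functions, evaluated at a new observation, is a latent design.

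\begin{lemma}[Reduction to One Observation]\label{lem:upper}
Suppose Assumption~\ref{ass:convex} holds and $\Theta$ is finite. Let $\ell:\Theta^2\to[0,\infty)$ be a loss and let $\Omega$ be a gauge with $\ell(\theta,\theta')\le\Omega(H^2,\iota)$ for every latent pair. Then, for every dictionary, some estimator obeys
\[
\sup_{\theta}\sup_{P\in\cP_\theta}\E\,\ell(\theta,\widehat\theta)\le\Omega\Big(\frac{2\log|\Theta|}n,\frac{2S}n\Big).
\]
\end{lemma}

\begin{proof}
Randomized estimators form a convex weak$^*$ compact subset of $L^\infty((\nu_X\otimes\nu)^n)^{\Theta}$. For a finitely supported prior on pairs $(\theta,P)$, the average risk is affine in the prior, and it is affine and weak$^*$ continuous in the estimator. Under these conditions the minimum over estimators and the supremum over priors can be exchanged (Kneser, 1952). So it suffices to find a good estimator for each such prior.

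Fix the prior, and attach to each atom its state function $u(\cdot)$ and its elements $M_j\in\cG_j$. Draw $i$ uniformly from $\{1,\dots,n\}$. Draw the estimate $\theta'$ from the posterior of $\theta$ given $W^{i-1}=(W_1,\dots,W_{i-1})$. Given $(i,W^{i-1})$, the variables $\theta$ and $\theta'$ are independent and identically distributed.

Let $Q_\vartheta$ be the conditional law of $(X_i,u(X_i),O_i)$ given $i$, $W^{i-1}$ and $\theta=\vartheta$. It is a finite mixture over atoms with parameter $\vartheta$. By convexity it is a latent design for $\vartheta$. Thus $(Q_\theta,Q_{\theta'})$ is a random latent pair.

Given $X_i$, the variables $V_1,\dots,V_j$ are functions of $M_{\le j}=(M_1,\dots,M_j)$. Data processing and the chain rule give
\[
\E\,I_j(Q_\theta)\le\frac1n\sum_{i=1}^nI(M_{\le j};W_i\mid W^{i-1},\theta)=\frac1nI(M_{\le j};W^n\mid\theta)\le\frac{S_j}n .
\]
The same bound holds for $Q_{\theta'}$, so $\E\iota_j\le2S_j/n$.

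Let $q_\vartheta$ be the density of $W_i$ under $Q_\vartheta$, and let $\bar q$ be its posterior average. Independent copies $A,A'$ in a Hilbert space satisfy $\E\|A-A'\|^2\le2\E\|A-c\|^2$ for every fixed $c$. Apply this conditionally, with $A=\sqrt{q_\theta}$ and $c=\sqrt{\bar q}$:
\[
\E H^2\le2\,\E\,\mathrm{KL}(q_\theta\|\bar q)=\frac2n\sum_{i=1}^nI(\theta;W_i\mid W^{i-1})\le\frac{2\log|\Theta|}n .
\]
Jensen's inequality for $\Omega$ completes the proof.
\end{proof}

For real parameters there is a version without the logarithm and without dependence on $K$. Let $\cL_{\le\tau}$ and $\cL_{\ge\tau}$ be the convex hulls of $\bigcup_{\theta\le\tau}\cL_\theta$ and $\bigcup_{\theta\ge\tau}\cL_\theta$.

\begin{theorem}[Real Parameters]\label{thm:real}
Let $\Theta\subset\R$ be bounded and let $\Omega$ be a gauge. Suppose that $\tau'-\tau\le\Omega(H^2,\iota)$ for all $\tau<\tau'$ and all latent pairs defined with $\cL_{\le\tau}$ and $\cL_{\ge\tau'}$ in place of $\cL_\theta$ and $\cL_{\theta'}$. Then $\Risk\le96\,\Omega(1/n,S/n)$.
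\end{theorem}

\section{Applications}\label{sec:app}

A learner usually offers a range of complexities, such as networks of increasing size. Let $\bar l=\lceil\log_2n\rceil$ and $\delta_l=\sqrt{2^l/n}$. A nuisance function has \emph{learning curve} $a=(a_l)_{l=0}^{\bar l}$, where $1\ge a_0\ge\dots\ge a_{\bar l}\ge0$, if for each $l$ it lies within $L^2(P_X)$ distance $a_l$ of a known class of log cardinality at most $2^l$. Each of these classes is one of the $\cG_j$. For a function bounded by one, the curve $a\equiv1$ imposes no restriction. Define
\[
l_a=\min\{l:a_l\le\delta_l\},\qquad\varepsilon_a=\delta_{l_a}.
\]
Then $\varepsilon_a\asymp\min_l(a_l+\delta_l)$, the usual first-stage rate under the best tuning. For two curves put $l_-=l_a\wedge l_b$, $l_+=l_a\vee l_b$ and
\begin{equation}\label{eq:J}
J_n(a,b)=(\varepsilon_a\wedge\varepsilon_b)^2+\sum_{l_-\le l<l_+}\delta_l\,(a_l\wedge b_l).
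\end{equation}
The sum is a segment of Dudley's entropy sum for the easier function. Since $a_l\wedge b_l\le\varepsilon_a\wedge\varepsilon_b$ in this range, we always have $J_n(a,b)\lesssim\varepsilon_a\varepsilon_b$. Constants in $\lesssim$ and $\asymp$ never depend on $n$ or on the curves.

\subsection{Nonlinear Treatment Effects}

\begin{assumption}[Partially Linear Model with a Link]\label{ass:te}
The variables in $O=(D,Y)$ are binary, and $\E[Y\mid D,X]=G(\theta_0D+f_0(X))$ with $|\theta_0|\le1$ and $|f_0|\le1$. The known link $G:[-2,2]\to(0,1)$ is twice continuously differentiable, with $G'>0$. The propensity score $e_0(X)=\E[D\mid X]$ lies in $[c_0,1-c_0]$, where $0<c_0<1/2$. The functions $f_0$ and $e_0$ have learning curves $a$ and $b$.
\end{assumption}

Set $\kappa_G=0$ if $G''/G'$ is constant, that is, if $G$ is affine or of the form $c_1+c_2e^{c_3t}$. Otherwise, as for logit and probit, set $\kappa_G=1$.

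\begin{corollary}[Nonlinear Treatment Effects]\label{cor:te}
Under Assumption~\ref{ass:te}, for all learning curves,
\[
\Risk\ \asymp\ n^{-1/2}+J_n(a,b)+\kappa_G\,\varepsilon_a^2 .
\]
\end{corollary}

Suppose that $f_0$ is the easier function and has a single class, with log cardinality $R\le n$ and error $a_f$. Then $J_n\asymp R/n+a_f\varepsilon_b$.

Next let $a_l=2^{-l/\alpha}$ and $b_l=2^{-l/\beta}$, as for classes with sup-norm entropies $\epsilon^{-\alpha}$ and $\epsilon^{-\beta}$. Since $J_n$ is symmetric, take $\alpha\le\beta$. Summing \eqref{eq:J} gives
\[
n^{-1/2}+J_n(a,b)\asymp
\begin{cases}
n^{-1/2},&\alpha<2\ \text{ or }\ \alpha=\beta=2,\\
n^{-1/2}\log n,&\alpha=2<\beta,\\
n^{-\frac{\alpha+\beta}{\alpha(2+\beta)}},&\alpha>2.
\end{cases}
\]
By comparison, the product $\varepsilon_a\varepsilon_b$ is $O(n^{-1/2})$ only when $\alpha\beta\le4$. For the logistic link, the oracle rate is attainable when the exponent of $f_0$ is below two and unattainable when it is above two, whatever the learning curve of the propensity score.

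\subsection{Missing Data}

\begin{assumption}[Outcome Missing at Random]\label{ass:md}
We observe $O=(D,DY)$ with $D$ and $Y$ binary. The target is $\theta_0=\E f_0(X)$, where $f_0(X)=\E[Y\mid D=1,X]$. The propensity score $e_0$ lies in $[c_0,1-c_0]$, where $0<c_0<1/2$. The functions $f_0$ and $e_0$ have learning curves $a$ and $b$.
\end{assumption}

\begin{corollary}[Missing Data]\label{cor:md}
Under Assumption~\ref{ass:md}, $\Risk\asymp n^{-1/2}+J_n(a,b)$ for all learning curves.
\end{corollary}

\subsection{Sparse Single Index Restrictions}

Consider a vector of restrictions of fixed dimension,
\[
\E\big[m\big(O,\Lambda(Z,g_0(X))^\top\theta_0,g_0(X)\big)\mid X\big]=0,
\]
which includes the equations that define $g_0$. Write $\xi=(t,\gamma)$ for the last two arguments of $m$.

\begin{assumption}[Single Index CMR]\label{ass:si}
There are constants $c_0,C_0>0$ such that:
\begin{enumerate}
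\item (Parameters) $\theta_0\in\R^p$, $\|\theta_0\|_0\le k$ and $\|\theta_0\|_1\le C_0$. The function $g_0$ takes values in a fixed compact convex set $\Gamma\subset\R^d$ and has learning curve $a$.
\item (Smoothness) Each coordinate of $\Lambda$ and its first two derivatives in $\gamma$ are bounded by $C_0$. So are $m$ and its first two derivatives in $\xi\in[-C_0^2,C_0^2]\times\Gamma$.
\item (Identification) The conditional law of $O$ lies in a dominated Borel family $\mathcal M$ that is closed under mixtures, and $|\int(m(o,\xi)-m(o,\xi'))\,\mu(do)|\ge c_0|\xi-\xi'|$ for all $\mu\in\mathcal M$ and all $\xi,\xi'$. The matrix $\E[\Lambda(Z,g_0(X))\Lambda(Z,g_0(X))^\top]$ has smallest eigenvalue at least $c_0$.
\end{enumerate}
\end{assumption}

With bounded data, the heterogeneous treatment effect model of NSS is the case $m=(1,D)^\top(Y-G(Dt+\gamma))$. Here $\mathcal M$ bounds the variance of $D$ from below, and $D$ need not be binary. Their static game is the case $m=(Y-G(t),D-\gamma)^\top$ and $\Lambda(z,\gamma)=(z,\gamma)$, where $D$ is the opponent's action.

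\begin{corollary}[Oracle Rate without Correction Terms]\label{cor:si}
Under Assumption~\ref{ass:si}, for every dictionary some estimator obeys, uniformly over the model and with constants free of $k$ and $p$,
\[
\E\|\widehat\theta-\theta_0\|_2\lesssim\sqrt{\frac{k\log(pn)}n}+\sqrt k\,J_n(a,1).
\]
\end{corollary}

We have $J_n(a,1)\asymp\varepsilon_a^2$ if $g_0$ lies in a finite class or if $a_l=2^{-l/\alpha}$ with $\alpha<2$. For $p\ge n$ the bound then has the form $\sqrt k(\sqrt{\log p/n}+g_n^2)$ of NSS, with $g_n=\varepsilon_a$. In their result $g_n$ must also bound the errors in the propensity score, weights and correction functions. Here those functions need not be estimable, and there is no growth condition on $k$.

\subsection{Necessity of Orthogonality and of the Rate $n^{-1/4}$}

\begin{assumption}[Smooth Likelihood]\label{ass:lik}
The density of $O$ given $X$ is $p_{\theta_0,g_0(X)}$, where $\theta_0$ lies in a compact interval and $g_0$ takes values in a compact convex set $\Gamma\subset\R^d$. For an interior point $(\theta_*,\gamma_*)$ whose density $p_*$ dominates the family, the map $(\theta,\gamma)\mapsto\lambda_{\theta,\gamma}=p_{\theta,\gamma}/p_*$ is $r\ge1$ times continuously differentiable into $L^2(p_*)$.
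\end{assumption}

Let $s=\partial_\theta\lambda_{\theta_*,\gamma_*}$ be the score. A moment $\psi\in L^2(p_*)$ is \emph{informative} if $\E_*\psi=0$ and $\E_*[\psi s]\ne0$. It is \emph{orthogonal of order $r$} if the derivatives of $\gamma\mapsto\E_{\theta_*,\gamma}\psi$ of orders $1,\dots,r$ vanish at $\gamma_*$. It is \emph{nuisance-free} if this map vanishes on all of $\Gamma$, as in functional differencing (Bonhomme, 2012).

\begin{corollary}[Necessary Conditions for the Oracle Rate]\label{cor:nec}
Under Assumption~\ref{ass:lik}, $\sqrt n\,\Risk\to\infty$ in each of the following cases.
\begin{enumerate}
\item[(i)] No informative moment is orthogonal of order $r$, and $g_0$ is known only to lie within sup-norm distance $g_n$ of a given estimate, where $g_n\to0$ and $n^{1/(2r)}g_n\to\infty$.
\item[(ii)] No informative moment is nuisance-free, and $g_0$ is known only to lie in a class of log cardinality at most $R_n$, where $R_n/\sqrt n\to\infty$.
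\end{enumerate}
\end{corollary}

With $r=1$, part (i) says that a Neyman-orthogonal moment must exist if any estimator attains the oracle rate from a first stage slower than $n^{-1/2}$. In part (ii), the first-stage rate $\sqrt{R_n/n}$ is slower than $n^{-1/4}$, and no order of orthogonality helps.

\begin{remark}[Orthogonality of every order is not enough]
Take the logistic model with $\theta_*\ne0$ and $D$ uniform on $[0,1]$, independent of $X$. Let $w(d)$ be the residual of $d\,G'(\gamma_*+\theta_*d)$ after projection in $L^2[0,1]$ on $G^{(j)}(\gamma_*+\theta_*d)$, $1\le j\le r$. These derivatives are polynomials in $G$ and the first function is not, so $w\ne0$. Hence $w(D)(Y-G(\gamma_*+\theta_*D))$ is informative and orthogonal of order $r$, for any $r$.

Now let $\psi$ be nuisance-free and put $\tilde w(d)=\psi(d,1)-\psi(d,0)$. By differentiation and analyticity, $\int_0^1\tilde w(x)G'(\gamma+\theta_*x)\,dx=0$ for all real $\gamma$. The Fourier transform of the logistic density has no real zeros, so $\tilde w=0$ and $\psi$ is not informative. Part (ii) therefore applies.
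\end{remark}

\appendix

\section{General Theory of Lower Bounds}\label{app:lower}

For a latent design put $\chi_j(Q)=\E\,\chi^2(Q_{O\mid X,V_1,\dots,V_j}\|Q_{O\mid X})$ and
\[
\Delta(Q)=\sum_{j=1}^K\min\Big\{\sqrt{8nI_j(Q)}\,e^{-R_j/4}+\frac{4nI_j(Q)}{R_j},\ \ 2e^{-R_j/2}\sqrt{e^{n\chi_j(Q)}-1}\Big\}.
\]

\begin{lemma}[Simulation of a Latent Pair]\label{lem:lower}
If a latent pair for $(\theta,\theta')$ obeys $\Delta(Q)+\Delta(Q')+2\sqrt n\,H<1$, then $\Risk\ge\rho(\theta,\theta')/2$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The dictionary.} Let $N_0=1$ and $N_j=2^{\lfloor R_j/\log2\rfloor-1}$ for $1\le j\le K$. Then $N_{j-1}$ divides $N_j$, and $e^{R_j}/4\le N_j\le e^{R_j}/2$. Let $N_{K+1}$ be a large multiple of $N_K$. Form a tree with $N_j$ nodes at depth $j$, in which nodes of equal depth have equally many children. The new covariate is $\widetilde X=(X,\Xi)$, where $\Xi$ has one independent uniform coordinate $\Xi_m$ for each node $m$ other than the root.

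A kernel between standard Borel spaces can be realized as a measurable function of its argument and a uniform variable. For a node $m$ of depth $j\le K$, use $\Xi_m$ to generate $V^m(\widetilde X)$ from the law of $V_j$ given $(X,V_1,\dots,V_{j-1})$ under $Q$, evaluated at the values attached to the ancestors of $m$. For a leaf $m$, generate $u^m(\widetilde X)$ in the same way from the law of $U$ given $(X,V_1,\dots,V_K)$. When $X\sim Q_X$, the variables along each path, together with $X$, have exactly the law of $(X,V_1,\dots,V_K,U)$ under $Q$.

Repeat this for $Q'$. Let $\cG_j$ contain the at most $2N_j$ functions of depth $j$ from both constructions, and let $\nu_X=(Q_X+Q'_X)\otimes\mathrm{Leb}$. For a leaf $m$, let $P_m$ be the law with $X\sim Q_X$, independent uniform $\Xi$, and $O\mid\widetilde X\sim\mu_{u^m(\widetilde X)}$. Then $P_m\in\cP_\theta$. Likewise $P'_m\in\cP_{\theta'}$.

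\textbf{Step 2. Likelihood ratios.} Let $P_*=Q_{XO}\otimes\mathrm{Leb}$, under which $\Xi$ is independent of $(X,O)$. Expectations below are under $P_*^n$. Write $q$ for conditional densities of $O$ under $Q$. For a node $m$, define
\[
L_m=\prod_{i=1}^n\frac{q(O_i\mid X_i,\ \text{values at $\widetilde X_i$ along the path to }m)}{q(O_i\mid X_i)} .
\]
Let $\bar L_j$ be the average of $L_m$ over depth $j$. Then $\bar L_0=1$, and $\bar L_{K+1}$ is the density of the uniform mixture of the $P_m^n$ with respect to $P_*^n$. For $m$ of depth $j\le K$,
\[
\E L_m=1,\qquad\E[L_m\log L_m]=nI_j(Q),\qquad\E L_m^2=(1+\chi_j(Q))^n .
\]
Condition on all $(X_i,O_i)$ and on all coordinates of the $\Xi_i$ of depth less than $j$. The variables $L_m$ of depth $j$ are then independent, and each has mean equal to the value at its parent. So $\bar L_j$ has conditional mean $\bar L_{j-1}$.

\textbf{Step 3. Soft covering.} Write $L_m=(L_m\wedge T)+(L_m-T)_+$ with $T>1$. Bound the first part by its conditional variance and the second by the triangle inequality:
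\begin{equation}\label{eq:cover}
\E|\bar L_j-\bar L_{j-1}|\le\sqrt{\E(L_m\wedge T-1)^2/N_j}+2\,\E(L_m-T)_+ .
\end{equation}
Let $\phi(x)=x\log x-x+1$. Since $\phi''\ge1/T$ on $(0,T]$ and $\phi'\ge\log T$ on $[T,\infty)$,
\[
(x\wedge T-1)^2\le2T\phi(x),\qquad(x-T)_+\le\phi(x)/\log T .
\]
For $j\le K$, the choice $T=e^{R_j/2}$ bounds \eqref{eq:cover} by the first entry of the minimum in $\Delta(Q)$. Letting $T\to\infty$ bounds it by the second. For $j=K+1$, \eqref{eq:cover} is arbitrarily small if we take first $T$ and then $N_{K+1}$ large. Hence $\E|\bar L_{K+1}-1|\le\Delta(Q)+o(1)$ as $N_{K+1}\to\infty$.

\textbf{Step 4. Testing.} The same bound holds for $Q'$. The mixtures of the $P_m^n$ and of the $P_m'^n$ are therefore at total variation distance at most $\frac12\Delta(Q)+\frac12\Delta(Q')+\sqrt nH+o(1)<\frac12$. Suppose an estimator had error at most $t<\rho(\theta,\theta')/2$ with probability at least $3/4$ throughout the model. The event $\{\rho(\widehat\theta,\theta)\le t\}$ would have probability at least $3/4$ under the first mixture and at most $1/4$ under the second. This is a contradiction.
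\end{proof}

\section{Proofs of Section 3}\label{app:main}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
\textbf{Step 1. Tests.} Fix a dictionary and $t>\Omega(1/n,S/n)$. For $\tau<\tau'$, apply Lemma~\ref{lem:upper} to the two convex hypotheses $\cL_{\le\tau}$ and $\cL_{\ge\tau'}$, with loss $\tau'-\tau$ for an error. A gauge obeys $\Omega(2x)\le2\Omega(x)$. So there is a test that answers ``low'' when $\theta\le\tau$ and ``high'' when $\theta\ge\tau'$, except with probability at most $2t/(\tau'-\tau)$. This is trivial if a hypothesis is empty. If the test does not err, ``low'' implies $\theta<\tau'$ and ``high'' implies $\theta>\tau$.

\textbf{Step 2. Bisection.} Let $h_l=48t\,2^l$. Start from $[-2h_L,2h_L]\supset\Theta$ with $L$ large. At stage $l=L,\dots,1$, the current interval is $[i,i+4]$ in units of $h_l$, with $i$ an integer. Run the test for $(i+1,i+2)$. If it answers low, keep $[i,i+2]$. Otherwise run the test for $(i+2,i+3)$, and keep $[i+1,i+3]$ after low and $[i+2,i+4]$ after high. The new interval has the required form for stage $l-1$. It still contains $\theta$ if the tests did not err.

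At each stage at most five possible intervals contain $\theta$, and they involve at most six tests. The probability that any of these tests errs at any stage is at most $\sum_{l\ge1}12t/h_l=1/4$. Otherwise the midpoint of the final interval is within $2h_0=96t$ of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Part (a).} Put $c=1/C_K$, so that $\sqrt c=1/(8(K+1))$. Take a latent pair with $nH^2\le c$ and $n\iota_j\le cR_j$. Since $\sqrt R\,e^{-R/4}\le\sqrt{2/e}$, each summand of $\Delta(Q)$ and $\Delta(Q')$ is at most $4\sqrt{c/e}+4c\le3\sqrt c$. Hence
\[
\Delta(Q)+\Delta(Q')+2\sqrt nH\le(6K+2)\sqrt c<1 .
\]
Apply Lemma~\ref{lem:lower} and take the supremum over pairs.

\textbf{Part (b).} Let $t$ be the value of $\omega$ in the claim. By the definition of $\omega$, every latent pair obeys
\[
1\{\rho(\theta,\theta')>t\}\le\frac n{C_K}\Big(\frac{H^2}{\log|\Theta_n|}+\sum_j\frac{\iota_j}{R_j}\Big).
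\]
Apply Lemma~\ref{lem:upper} to the submodel $\Theta_n$ with this loss and gauge. Since $S_j\le jR_j$, the error exceeds $t$ with probability at most $(2+K(K+1))/C_K\le1/32$. Passing from the submodel to a general $P$ adds at most $r$ to the error and $1/8$ to this probability.

\textbf{Part (c).} Choose a law in $\cL$, and let $Q^\circ$ be the latent design with this law of $U$ and with $X=U$. It has $I_j(Q^\circ)=0$. Given a latent pair and $M\ge1$, mix each of its designs with $Q^\circ$, using weights $1/M$ and $1-1/M$, on the disjoint union of the covariate spaces. This divides $H^2$, every $\iota_j$, and $\theta-\theta'$ by $M$. Thus
\begin{equation}\label{eq:scale}
\omega(Mx,My)\le M\,\omega(x,y).
\end{equation}
The lower bound follows from part (a) and \eqref{eq:scale}.

For the upper bound write $\omega_n=\omega(1/n,1/n)$. By \eqref{eq:scale}, every latent pair obeys
\[
|\theta-\theta'|\le\omega_n\Big(1+nH^2+\sum_jn\iota_j/R_j\Big).
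\]
The unions $\bigcup_{\theta\le\tau}\cL_\theta$ and $\bigcup_{\theta\ge\tau}\cL_\theta$ are already convex. So Theorem~\ref{thm:real} applies with this gauge and gives $\Risk\le96\,\omega_n(2+K(K+1)/2)\le3C_K\omega_n$.
\end{proof}

\section{Proofs of Section 4}\label{app:app}

Order the classes by their level $l$. In a latent design, let $\cF_l$ be generated by $X$ and all approximations of level at most $l$. Re-index $\iota$ so that $\iota_l$ is the sum of $I(\cF_l;O\mid X)$ over the two designs of a pair. The corresponding cumulative complexity is at most $4\cdot2^l=4n\delta_l^2$.

Write $A_l=\E[A\mid\cF_l]$, $\bar A=\E[A\mid X]$, $t_l=\delta_l+\sqrt{\iota_l}$, and $\|\cdot\|$ for the $L^2$ norm. Let $\mu_l$ and $\bar\mu$ be the laws of $O$ given $\cF_l$ and given $X$. Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\|\TV(\mu_l,\bar\mu)\|\le\sqrt{\iota_l}.
\end{equation}
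For a latent pair, let $\pi=Q_X\wedge Q'_X$ and $h(x)=H(Q_{O\mid x},Q'_{O\mid x})$. Since $H^2=H^2(Q_X,Q'_X)+\int h^2\sqrt{dQ_X\,dQ'_X}$,
\begin{equation}\label{eq:overlap}
\int d\pi\ge1-H,\qquad\int h^2\,d\pi\le H^2 .
\end{equation}
Primes on conditional quantities refer to $Q'$. Finally, define
\[
\Phi(\iota)=J_n(a,b)+t_{l_-}^2+\sum_{l_-\le l<l_+}t_{l+1}(a_l\wedge b_l).
\]
This function is concave and nondecreasing, and $\Phi(\iota)\lesssim J_n(a,b)$ when $\iota_l\le8\delta_l^2$ for all $l$.

\begin{lemma}[Covariance under Information Constraints]\label{lem:cov}
Suppose that, for $l_-\le l\le l_+$,
\[
\|A-A_l\|\lesssim a_l,\qquad\|B-B_l\|\lesssim b_l,\qquad\|A_l-\bar A\|+\|B_l-\bar B\|\lesssim t_l .
\]
Then $\E|\Cov(A,B\mid X)|\lesssim\Phi(\iota)$.
\end{lemma}

\begin{proof}
Martingale increments are orthogonal given $X$. By Cauchy--Schwarz, $\E|\Cov(A,B\mid X)|$ is at most
\[
\|A_{l_-}-\bar A\|\|B_{l_-}-\bar B\|+\sum_{l_-\le l<l_+}\|A_{l+1}-A_l\|\|B_{l+1}-B_l\|+\|A-A_{l_+}\|\|B-B_{l_+}\| .
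\]
The first term is $\lesssim t_{l_-}^2$. The increments obey $\|A_{l+1}-A_l\|\lesssim a_l\wedge t_{l+1}$ and $\|B_{l+1}-B_l\|\lesssim b_l\wedge t_{l+1}$, so their product is $\lesssim t_{l+1}(a_l\wedge b_l)$. The last term is $\lesssim\delta_{l_+}(a_{l_+}\wedge b_{l_+})$. This is at most the first term of \eqref{eq:J} if $l_+=l_-$, and at most $\sqrt2$ times its last summand otherwise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:te}]
\textbf{Step 1. Covariance.} In a latent design let $e$ and $f$ be the latent nuisance values, and put $m=G(f)$. The learning curves give $\|m-m_l\|\lesssim a_l$ and $\|e-e_l\|\le b_l$. These bounds also hold for state laws in $\cL_{\le\tau}$ or $\cL_{\ge\tau}$. Since $e_l=\E[D\mid\cF_l]$, \eqref{eq:pinsker} gives $\|e_l-\bar e\|\le t_l$.

Define $y_d=\E[Y\mid D=d,X]$ for $d=0,1$, and
\[
y_{0l}=\E[Y\mid D=0,\cF_l]=m_l-\frac{\Cov(e,m\mid\cF_l)}{1-e_l}.
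\]
By overlap and \eqref{eq:pinsker}, $\|y_{0l}-y_0\|\lesssim\sqrt{\iota_l}$. Both $e$ and $m$ are bounded, so $\|y_{0l}-m_l\|\lesssim a_l\wedge b_l$, which is at most $\delta_l$ for $l\ge l_-$. As $\bar m$ is the projection of $m_l$ on the functions of $X$,
\[
\|m_l-\bar m\|\le\|m_l-y_0\|\lesssim t_l\qquad(l\ge l_-).
\]
Lemma~\ref{lem:cov} and the triangle inequality at level $l_a$ now give
\begin{equation}\label{eq:twobounds}
\E|\Cov(e,m\mid X)|\lesssim\Phi(\iota),\qquad\|m-y_0\|\lesssim t_{l_a}.
\end{equation}

\textbf{Step 2. Upper bound.} Let $\Psi_\tau(y)=G(G^{-1}(y)+\tau)$ on $[G(-1),G(1)]$. Its derivative at $G(f)$ is $G'(f+\tau)/G'(f)$. So $\Psi_\tau$ is affine for all $|\tau|\le1$ exactly when $\kappa_G=0$.

Take a pair as in Theorem~\ref{thm:real}; necessarily $-1\le\tau<\tau'\le1$. Under $Q$ the latent mean of a treated outcome is at most $\Psi_\tau(m)$, so $y_1\le\E[e\Psi_\tau(m)\mid X]/\bar e$. Expand $\Psi_\tau$ around $y_0$ and use the identity $\E[e(m-y_0)\mid X]=\Cov(e,m\mid X)/(1-\bar e)$. This gives $y_1\le\Psi_\tau(y_0)+C\zeta$, where
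\[
\zeta=|\Cov(e,m\mid X)|+\kappa_G\,\E[(m-y_0)^2\mid X].
\]
In the same way, $y_1'\ge\Psi_{\tau'}(y_0')-C\zeta'$. Now $\Psi_{\tau'}-\Psi_\tau\gtrsim\tau'-\tau$ and $|y_d-y_d'|\lesssim h$. Therefore $\tau'-\tau\lesssim h+\zeta+\zeta'$ holds $\pi$-almost everywhere. If $H\le1/2$, integration with \eqref{eq:overlap} and \eqref{eq:twobounds} yields
\[
\tau'-\tau\lesssim H+\Phi(\iota)+\kappa_G\,t_{l_a}^2 .
\]
If $H>1/2$ this holds trivially. The right side is a gauge, so Theorem~\ref{thm:real} gives the upper bound.

\textbf{Step 3. A family of latent pairs.} Let $X$ be constant and let $\sigma_0,\dots,\sigma_{\bar l}$ be independent uniform signs. Take amplitudes with
\begin{equation}\label{eq:amp}
0\le x_l,w_l\le\delta_l,\qquad\sum_{j>l}x_j\le5a_l,\qquad\sum_{j>l}w_j\le5b_l\qquad\text{for all }l .
\end{equation}
Fix $(\theta,f^\circ)\in(-1,1)^2$ and a small constant $\eta>0$. Define $Q$ by the parameter $\theta$ and
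\[
m=G(f^\circ)+\eta\sum_lx_l\sigma_l,\qquad e=\frac12+\eta\sum_lw_l\sigma_l .
\]
The approximations of level $l$ use the partial sums up to $l$, with $G^{-1}$ applied in the case of $f$. Since $\sum_{j\le l}\delta_j\le4\delta_l$ and $\delta_{\bar l}<2$, all range and approximation constraints hold for small $\eta$.

The cell probabilities of $O$ are bounded below and Lipschitz in $(m,e)$. Conditioning on $\sigma_0,\dots,\sigma_l$, or on any function of them, changes these probabilities by at most $C\eta\delta_l$. So each class $j$ of level $l$ has $n\chi_j(Q)\le C\eta^22^l$. If $C\eta^2\le1/2$, the inequality $e^x-1\le xe^x$ gives
\[
\Delta(Q)\lesssim\eta\sum_{l\ge0}2^{l/2}e^{-2^l/4}\lesssim\eta .
\]
Let $Q'$ have a constant state with exact approximations, given by
\[
e'=\tfrac12,\qquad f'=G^{-1}(y_0),\qquad\theta'=G^{-1}(y_1)-G^{-1}(y_0),
\]
where $y_0,y_1$ are computed under $Q$. For small $\eta$ these values are admissible. Then $H=0$ and $\Delta(Q')=0$, and Lemma~\ref{lem:lower} gives
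\begin{equation}\label{eq:gap}
\Risk\ge|\theta'-\theta|/2\gtrsim|y_1-\Psi_\theta(y_0)| .
\end{equation}

\textbf{Step 4. The term $J_n$.} Take $\theta=f^\circ=0$. Then $y_1-y_0=4\Cov(e,m)=4\eta^2\sum_lx_lw_l$. This expression and \eqref{eq:amp} are symmetric in the two functions, so assume $l_a\le l_b$. Set the amplitudes to zero outside $[l_a,l_b]$. Inside, put
\[
w_l=\delta_l,\qquad x_{l_a}=\delta_{l_a},\qquad x_l=\tilde a_{l-1}-\tilde a_l\quad(l_a<l\le l_b),
\]
where $\tilde a_l=a_l1\{l<l_b\}$. Condition \eqref{eq:amp} holds because $a_{l_a}\le\delta_{l_a}$, $a_l>\varepsilon_a/\sqrt2$ for $l<l_a$, and $b_l>\varepsilon_b/\sqrt2$ for $l<l_b$. Summation by parts gives
\[
\sum_lx_lw_l\ge\varepsilon_a^2+(\sqrt2-1)\sum_{l_a\le l<l_b}a_l\delta_l\gtrsim J_n(a,b).
\]
Hence $\Risk\gtrsim J_n(a,b)$ by \eqref{eq:gap}.

\textbf{Step 5. The other terms.} If $\kappa_G=1$, choose an interior $(\theta,f^\circ)$ at which the second derivative of $\Psi_\theta$ at $G(f^\circ)$ is nonzero. Let $x_{l_a}=\varepsilon_a$ be the only nonzero amplitude. Then $y_0=G(f^\circ)$, and $y_1-\Psi_\theta(y_0)$ is half a second difference of $\Psi_\theta$ with step $\eta\varepsilon_a$. For small fixed $\eta$, \eqref{eq:gap} gives $\Risk\gtrsim\varepsilon_a^2$.

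Finally, two constant states with parameters $0$ and $\eta/\sqrt n$ and the same nuisance values have $\Delta=0$ and $H\lesssim\eta/\sqrt n$. So $\Risk\gtrsim n^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:md}]
Step 1 above, with $m=f$ and the two values of $D$ exchanged, gives $\E|\Cov(e,f\mid X)|\lesssim\Phi(\iota)$. In a latent design,
\[
\theta=\E f=\E y_1-\E[\Cov(e,f\mid X)/\bar e].
\]
By \eqref{eq:overlap}, $|\E_Qy_1-\E_{Q'}y_1'|\lesssim H$. Thus $|\theta-\theta'|\lesssim H+\Phi(\iota)$. The target is an average parameter, so the unions in Theorem~\ref{thm:real} are convex and that theorem gives the upper bound.

For the lower bound use Steps 3 and 4 with $f=\frac12+\eta\sum_lx_l\sigma_l$. Let $Q'$ have the constant state $e'=1/2$, $f'=y_1$. Then $H=0$ and $\theta'-\theta=2\Cov(e,f)\gtrsim J_n(a,b)$. Two constant states give the term $n^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:si}]
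\textbf{Step 1. Discretization.} The parameter space has a subset $\Theta_n$ that approximates every point to within $1/n$ in $\ell_1$, with $\log|\Theta_n|\lesssim k\log(pn)$. For $\theta\in\Theta_n$, enlarge $\cL_\theta$ by requiring only that the conditional moment be at most $C/n$ in norm. These sets are convex, and every law of the original model is admissible for its approximating point. We apply Lemma~\ref{lem:upper} to this finite model. Throughout, $b\equiv1$, so $l_-=l_a$ and $l_+=\bar l$.

\textbf{Step 2. Dispersion of the state.} In a latent design let $\gamma$ be the nuisance value and $\xi=(\Lambda(Z,\gamma)^\top\theta,\gamma)$. This is Lipschitz in $\gamma$, so $\|\xi-\xi_l\|\lesssim a_l$. The CMR gives $\|\int m(o,\xi_l)\,\mu_l(do)\|\lesssim a_l+1/n$. By \eqref{eq:pinsker}, for $l\ge l_a$,
\[
\Big\|\int m(o,\xi_l)\,\bar\mu(do)\Big\|\lesssim t_l .
\]
Let $\xi_l^*$ be an independent copy of $\xi_l$ given $X$. Since $\bar\mu\in\mathcal M$, identification gives $\|\xi_l-\bar\xi\|\le\|\xi_l-\xi_l^*\|\lesssim t_l$. In particular, $\|\xi-\bar\xi\|^2\lesssim t_{l_a}^2\le\Phi(\iota)$.

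\textbf{Step 3. The observed law nearly obeys the CMR.} Let $B=\int\nabla_\xi m(o,\bar\xi)\,\mu_U(do)$. It is bounded, and $\|B_l-\bar B\|\lesssim t_l$ by \eqref{eq:pinsker}. A Taylor expansion around $\bar\xi$ gives
\[
\E[m(O,\xi)\mid X]=\int m(o,\bar\xi)\,\bar\mu(do)+\E[B(\xi-\bar\xi)\mid X]+\mathrm{rem},
\]
where $|\mathrm{rem}|\lesssim\E[|\xi-\bar\xi|^2\mid X]$. The left side has norm at most $C/n$. Lemma~\ref{lem:cov} applies to each entry of the middle term. Hence $\E\zeta\lesssim\Phi(\iota)$, where
\[
\zeta=\Big|\int m(o,\bar\xi)\,\bar\mu(do)\Big|+\E[|\xi-\bar\xi|^2\mid X].
\]

\textbf{Step 4. Comparison of two designs.} Let $\vartheta=\theta-\theta'$ and $\phi=\Lambda(Z,\bar\gamma)^\top\vartheta$, so that $|\phi|\lesssim\|\vartheta\|_1\lesssim1$. Identification under $\bar\mu$ gives $|\bar\xi-\bar\xi'|\lesssim\zeta+\zeta'+h$, $\pi$-almost everywhere. The first coordinate of $\bar\xi$ differs from $\Lambda(Z,\bar\gamma)^\top\theta$ by at most $C\zeta$, and similarly under $Q'$. Since $\Lambda(Z,\cdot)^\top\theta'$ is Lipschitz, it follows that $|\phi|\lesssim\zeta+\zeta'+h$. Multiply by $|\phi|$, integrate, and use \eqref{eq:overlap}:
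\[
\int\phi^2\,d\pi\lesssim\|\vartheta\|_1\Phi(\iota)+H^2 .
\]
The same bound holds for $\E_Q\phi^2$, because $dQ_X\le2\,d\pi+2(\sqrt{dQ_X}-\sqrt{dQ'_X})^2$. The eigenvalue condition then yields
\[
c_0\|\vartheta\|_2^2\le\E_Q(\Lambda(Z,\gamma)^\top\vartheta)^2\lesssim\E_Q\phi^2+\|\vartheta\|_1^2\|\gamma-\bar\gamma\|^2\lesssim\|\vartheta\|_1\Phi(\iota)+H^2 .
\]
As $\|\vartheta\|_1\le\sqrt{2k}\|\vartheta\|_2$, we obtain $\|\vartheta\|_2\lesssim H+\sqrt k\,\Phi(\iota)$. Lemma~\ref{lem:upper} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nec}]
\textbf{Step 1. A common construction.} Here $K=0$ in case (i) and $K=1$ in case (ii), and norms are in $L^2(p_*)$. Fix $A>0$, and put $t=A/\sqrt n$ and $\eta=1/(2A\sqrt{C_K})$. Suppose that finitely supported signed measures $\sigma_n$ on $\Gamma$ obey, for large $n$,
\begin{equation}\label{eq:signed}
|\sigma_n|(\Gamma)\to0,\qquad\Big\|ts-\int(\lambda_{\theta_*,\gamma}-1)\,\sigma_n(d\gamma)\Big\|\le\eta t .
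\end{equation}
Let $X$ be constant. Under $Q$, the parameter is $\theta_*$ and the latent nuisance value has law $\sigma_n^+$, completed to a probability by an atom at $\gamma_*$. Under $Q'$, the parameter is $\theta_*+t$ and $\sigma_n^-$ replaces $\sigma_n^+$. The densities $q,q'$ of $O$ obey
\[
\frac{q'-q}{p_*}=ts-\int(\lambda_{\theta_*,\gamma}-1)\,\sigma_n(d\gamma)+o(t),
\]
because $\partial_\theta\lambda$ is continuous and bounded and $|\sigma_n|(\Gamma)\to0$. Also $q\ge p_*/2$ eventually. Therefore, for large $n$,
\[
H^2\le\int(q-q')^2/q\le2(\eta t+o(t))^2\le1/(C_Kn).
\]
If the remaining constraints hold, Theorem~\ref{thm:main}(a) gives $\liminf\sqrt n\,\Risk\ge A/2$. Since $A$ is arbitrary, this proves the claim.

\textbf{Step 2. Case (i).} Project $s$ on the span of the derivatives $\partial_\gamma^\alpha\lambda_{\theta_*,\gamma_*}$ with $1\le|\alpha|\le r$. A nonzero residual would be informative and orthogonal of order $r$. So $s=\sum_\alpha c_\alpha\partial_\gamma^\alpha\lambda_{\theta_*,\gamma_*}$. Let $\sigma_{\alpha,n}$ be the signed measure that computes the forward difference quotient of order $\alpha$ at $\gamma_*$, with step $g_n/r$. It has total mass zero, total variation $O(g_n^{-r})$, and support within $g_n$ of $\gamma_*$. Then $\sigma_n=t\sum_\alpha c_\alpha\sigma_{\alpha,n}$ obeys \eqref{eq:signed} with error $o(t)$, since $tg_n^{-r}\to0$. Both designs are admissible for the estimate $\widehat g\equiv\gamma_*$.

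\textbf{Step 3. Case (ii).} By the same projection argument, $s$ lies in the closed span of $\{\lambda_{\theta_*,\gamma}-1:\gamma\in\Gamma\}$. So \eqref{eq:signed} holds with $\sigma_n=t\sigma$ for a fixed finitely supported $\sigma$. Mutual information is at most the average divergence from any fixed law. In each design this gives
\[
I_1\le\E\,\chi^2(p_{\theta,\gamma}\|p_*)=O(t)=o(R_n/n).
\]
Thus $\iota_1\le R_n/(C_Kn)$ for large $n$.
\end{proof}

\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Balakrishnan, S., E. H. Kennedy and L. Wasserman (2023). The fundamental limits of structure-agnostic functional estimation. arXiv:2305.04116.

Bonhomme, S. (2012). Functional differencing. \emph{Econometrica} 80.

Bonhomme, S., K. Jochmans and M. Weidner (2024). A Neyman-orthogonalization approach to the incidental parameter problem. Preprint.

Cai, T. T. and Z. Guo (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. \emph{Annals of Statistics} 45.

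Chernozhukov, V., D. Chetverikov, M. Demirer, E. Duflo, C. Hansen, W. Newey and J. Robins (2018). Double/debiased machine learning for treatment and structural parameters. \emph{Econometrics Journal} 21.

Cuff, P. (2013). Distributed channel synthesis. \emph{IEEE Transactions on Information Theory} 59.

Donoho, D. L. and R. C. Liu (1991). Geometrizing rates of convergence, II. \emph{Annals of Statistics} 19.

Foster, D. J., S. M. Kakade, J. Qian and A. Rakhlin (2021). The statistical complexity of interactive decision making. arXiv:2112.13487.

Foster, D. J. and V. Syrgkanis (2023). Orthogonal statistical learning. \emph{Annals of Statistics} 51.

Gu, Y. (2025). Open problem: structure-agnostic minimax risk for partial linear model. \emph{Conference on Learning Theory}.

Gu, Y. (2026). Optimal use of a black-box learner in semiparametric estimation. arXiv:2607.21541.

Gu, Y., Q. Yin, T. Cai and J. Fan (2026). Optimally taming biases in black-box models for efficient semiparametric estimation. arXiv:2606.06368.

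Han, T. S. and S. Verd\'u (1993). Approximation theory of output statistics. \emph{IEEE Transactions on Information Theory} 39.

Hirshberg, D. A. and S. Wager (2021). Augmented minimax linear estimation. \emph{Annals of Statistics} 49.

Hu, H. and D. Simchi-Levi (2026). Sharp structure-agnostic minimax risk for partial linear models. arXiv:2609.07997.

Jin, J., L. Mackey and V. Syrgkanis (2025). It's hard to be normal: the impact of noise on structure-agnostic estimation. arXiv:2507.02275.

Jin, J. and V. Syrgkanis (2025). Sharp structure-agnostic lower bounds for general linear functional estimation. arXiv:2512.17341.

Kneser, H. (1952). Sur un th\'eor\`eme fondamental de la th\'eorie des jeux. \emph{Comptes Rendus de l'Acad\'emie des Sciences} 234.

Mackey, L., V. Syrgkanis and I. Zadik (2018). Orthogonal machine learning: power and limitations. \emph{International Conference on Machine Learning}.

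Nekipelov, D., V. Semenova and V. Syrgkanis (2022). Regularised orthogonal machine learning for nonlinear semiparametric models. \emph{Econometrics Journal} 25. First circulated in 2018.

Polyanskiy, Y. and Y. Wu (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

Robins, J., L. Li, E. Tchetgen and A. van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In \emph{Probability and Statistics: Essays in Honor of David A. Freedman}.

Robins, J. and Y. Ritov (1997). Toward a curse of dimensionality appropriate (CODA) asymptotic theory for semi-parametric models. \emph{Statistics in Medicine} 16.

Robins, J. and A. Rotnitzky (2001). Comment on ``Inference for semiparametric models: some questions and an answer.'' \emph{Statistica Sinica} 11.

Russo, D. and B. Van Roy (2016). An information-theoretic analysis of Thompson sampling. \emph{Journal of Machine Learning Research} 17.

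Wyner, A. D. (1975). The common information of two dependent random variables. \emph{IEEE Transactions on Information Theory} 21.

Yang, Y. and A. Barron (1999). Information-theoretic determination of minimax rates of convergence. \emph{Annals of Statistics} 27.

\endgroup
\end{document}
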